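\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Conjecture}[theorem]{Conjecture}

\begin{document}
\title[Non-diagonal Solutions of Vinogradov Systems]{Non-diagonal Solutions of \\ Vinogradov Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that almost all solutions to the Vinogradov system of degree $k$ in $2s$ variables are diagonal, with a power saving, whenever $s \leq (1/4 - o(1))k^2$ or $s \leq 2k-3$. This was previously known for $s \leq k+1$, and is conjectured for $s < k(k+1)/2$.
\end{abstract}

\maketitle

\section{Introduction}

Given natural numbers $s$, $k$ and $X$, let $J_{s,k}(X)$ count the solutions to the Vinogradov system
\begin{equation} \label{vin}
x_1^j + \dots + x_s^j = y_1^j + \dots + y_s^j \quad (1 \leq j \leq k)
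\end{equation}
with all variables in $[X] = \{1, \dots, X\}$. A solution is \emph{diagonal} if $(x_1, \dots, x_s)$ is a rearrangement of $(y_1, \dots, y_s)$. There are $s!X^s + O(X^{s-1})$ of these, and we write $N_{s,k}(X)$ for the number of remaining solutions. By Newton's identities, $N_{s,k}(X) = 0$ when $s \leq k$. The main conjecture in Vinogradov's mean value theorem, proved by Wooley \cite{Wo2016, Wo2019} and by Bourgain, Demeter and Guth \cite{BDG2016}, gives $J_{s,k}(X) \ll X^{s + \epsilon}$ for all $s \leq k(k+1)/2$. This determines the exponent, but it leaves open the possibility that most solutions are non-diagonal. Excluding this possibility is known as the paucity problem. Our main result does so for a range of $s$ which is quadratic in $k$.

\begin{theorem} \label{main}
There is an absolute constant $c>0$ with the following property. If $s$ and $k$ are natural numbers satisfying
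\[ s \leq \frac{k^2}{4} - c k^{3/2}, \]
then there exists $\delta = \delta(k) > 0$ such that $N_{s,k}(X) \ll_k X^{s - \delta}$. Consequently,
\begin{equation} \label{asymp}
J_{s,k}(X) = s! X^s + O_k(X^{s-\delta}).
\end{equation}
\end{theorem}

This says nothing when $k$ is small. Our second result covers a linear range, but does so in every degree.

\begin{theorem} \label{small}
The conclusion of Theorem \ref{main} holds whenever $s \leq 2k-3$. In particular, it holds for $s = k+2$ and all $k \geq 5$.
\end{theorem}

We briefly review what was known. Hua \cite{Hu1965} showed that $J_{k+1,k}(X) \ll X^{k+1+\epsilon}$, and Vaughan and Wooley \cite{VW1995, VW1997} established \eqref{asymp} for $s = k+1$ and $k \geq 3$. Their arguments use a polynomial identity special to the case $s = k+1$, which reduces the problem to one about divisors. The upper bound $J_{s,k}(X) \ll X^{s+\epsilon}$ was extended to $s \leq (k+1)^2/4$ by Ford and Wooley \cite{FW2014}, and then to the full range in the works cited above. Paucity has been proved for several related systems (see, for instance, \cite{SW2010, Wo2023}). For \eqref{vin} itself, we are not aware of any pair $(s,k)$ with $s \geq k+2$ for which an asymptotic formula dominated by the diagonal was known.

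The circle method predicts a non-diagonal contribution of size about $X^{2s - k(k+1)/2}$, and this suggests the following well-known conjecture.

\begin{Conjecture} \label{conj}
If $1 \leq s < k(k+1)/2$, then $J_{s,k}(X) \sim s! X^s$ as $X \to \infty$.
\end{Conjecture}

The conclusion is false for $s > k(k+1)/2$, and also for $(s,k) = (3,2)$, see \cite{BB2010}. Thus the range in Theorem \ref{main} has the correct order of magnitude. We do not prove Conjecture \ref{conj} in full: for large $k$, our result covers asymptotically one half of the conjectured range.

Our approach comes from Mudgal's Balog-Szemer\'edi-Gowers theorem for Vinogradov systems \cite{Mu2020}, which in turn builds on work of Borenstein and Croot \cite{BC2011}. There, an abundance of solutions is recorded as a dense hypergraph, whose edges are cut into two halves. One passes repeatedly to denser or more structured pieces, and the sharp mean value estimate, applied at half the length, shows that no such piece can have a small sumset \cite[Lemma 4.2]{Mu2020}. We apply this idea to the hypergraph of non-diagonal solutions.

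In outline, suppose that $s$ is the least length at which there are about $X^s$ non-diagonal solutions. We place one variable in a residue class modulo a prime $p$. Gluing two solutions along slightly fewer than half of their variables produces a new non-diagonal solution in which the number of such variables has doubled. After about $\log_2 s$ steps, more than half of the variables lie in a single class, and we have lost a factor of about $p^{2s}$ against the mean value estimate. The other variables then satisfy congruences modulo $p, p^2, \dots, p^k$, which confine them to a set of density $p^{-k(k+1)/2}$. This is too small when $2s$ is appreciably less than $k(k+1)/2$. The gluing is a standard use of the Cauchy-Schwarz inequality, and the congruences are those of Linnik \cite{Li1943}, which also drive efficient congruencing. The main difficulty is to stop the two glued solutions from cancelling one another.

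The paper is organised as follows. In \S2, we set up a minimal counterexample and prove the half-length estimates. In \S3, we deduce Theorem \ref{main} from a construction, Lemma \ref{build}, which is carried out in \S4. Theorem \ref{small} is proved in \S5, and \S6 contains consequences for weighted exponential sums and for sumsets.

\section{Preliminaries}

We fix $k$, and write
\[ \sigma = k(k+1)/2 \quad \text{and} \quad \gamma(z) = (z, z^2, \dots, z^k). \]
As usual, $e(\theta) = e^{2 \pi i \theta}$. All integrals and norms are taken over $[0,1)^k$. Implicit constants may depend on $k$ and $\epsilon$ unless we say otherwise. The only deep result that we need is the following \cite{BDG2016, Wo2016, Wo2019}.

\begin{theorem} \label{vmvt}
If $1 \leq r \leq \sigma$ and $\epsilon > 0$, then $J_{r,k}(X) \ll X^{r + \epsilon}$.
\end{theorem}

Since \eqref{vin} is invariant under translations and dilations, the same bound holds when $[X]$ is replaced by any arithmetic progression with $X$ terms. We also use a standard form of Linnik's lemma.

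\begin{lemma} \label{linnik}
Let $p > k$ be prime, let $1 \leq l \leq k$ and $N \geq 1$, and let $\eta_1, \dots, \eta_l \in \{\pm 1\}$. For any integers $h_1, \dots, h_l$, the system
\[ \eta_1 z_1^j + \dots + \eta_l z_l^j \equiv h_j \pmod{p^N} \quad (1 \leq j \leq l) \]
has at most $l!$ solutions modulo $p^N$ with $z_1, \dots, z_l$ pairwise incongruent modulo $p$.
\end{lemma}

\begin{proof}
The Jacobian equals $\pm l! \prod_{i<j} (z_i - z_j)$, which is not divisible by $p$. By B\'ezout's theorem there are at most $l!$ non-singular solutions modulo $p$, and by Hensel's lemma each of them has exactly one lift.
\end{proof}

Both of our theorems are proved by contradiction, from the same starting point. Until the end of \S5, we suppose that $s \leq \sigma$ is the \emph{least} natural number for which there is no $\delta > 0$ with $N_{s,k}(X) \ll X^{s - \delta}$. Then $s \geq k+1$, and there exists $\delta_0 \in (0, 1/2]$ such that
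\begin{equation} \label{minimal}
N_{r,k}(X) \ll X^{r - \delta_0} \quad (1 \leq r < s).
\end{equation}
Moreover, $N_{s,k}(X) \geq X^{s - o(1)}$ as $X$ tends to infinity through some sequence. From now on, $X$ is a large member of this sequence, and $U \lesssim V$ means that $U \leq X^{o(1)} V$. Our arguments involve a bounded number of choices of index sets and of cases. By passing to a subsequence, we may assume that these do not depend on $X$.

We fix $\tau > 0$, sufficiently small in terms of $k$ and $\delta_0$, and we work with a prime $p \in [X^{\tau}, 2X^{\tau}]$. In every expression $p^{O(1)}$ below, the exponent is bounded in terms of $k$ alone. Hence we may assume that $p^{O(1)} \leq X^{\delta_0/2}$.

\begin{lemma} \label{prime}
The prime $p$ can be chosen so that \eqref{vin} has $\gtrsim X^s$ solutions whose $2s$ entries are pairwise incongruent modulo $p$.
\end{lemma}

\begin{proof}
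By \eqref{minimal}, there are $O(X^{s - \delta_0})$ non-diagonal solutions with $x_i = y_j$ for some $i,j$. Put $f(\alpha) = \sum_{x \leq X} e(\alpha \cdot \gamma(x))$. By H\"older's inequality and Theorem \ref{vmvt}, the number of solutions with two equal entries on the same side is
\[ \ll \int |f(2\alpha)| |f(\alpha)|^{2s-2} \, d\alpha \leq J_{s,k}(X)^{1 - 1/(2s)} \lesssim X^{s - 1/2}. \]
Thus $\gtrsim X^s$ solutions have distinct entries. For each of them, only $O(1/\tau)$ primes exceeding $X^{\tau}$ divide a difference of two entries. The number of primes in $[X^{\tau}, 2X^{\tau}]$ tends to infinity, and so the lemma follows by averaging.
\end{proof}

We fix this prime, along with an integer $\xi$ such that $x_1 \equiv \xi \pmod p$ for a proportion at least $1/p$ of the solutions in Lemma \ref{prime}.

We now define the hypergraphs that we work with. A \emph{configuration} consists of a set $I$ of $2n \geq 2$ indices, signs $\eta_i \in \{\pm 1\}$ with $\sum_{i \in I} \eta_i = 0$, a partition of $I$ into a set $F$ of \emph{fine} indices and a set $C$ of \emph{coarse} indices, and a set $G \subseteq [X]^I$ with the following properties.
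\begin{enumerate}
\item[(i)] Every $z \in G$ satisfies $\sum_{i \in I} \eta_i \gamma(z_i) = 0$.
\item[(ii)] Every $z \in G$ satisfies $z_i \equiv \xi \pmod p$ for all $i \in F$.
\item[(iii)] The sets $\{z_i \ | \ z \in G\}$, for $i \in I$, are pairwise disjoint.
\end{enumerate}
We usually refer to the configuration simply as $G$. Suppose that a set satisfies (i) and (ii), and that each of its elements has distinct entries. Colouring $[X]$ at random with the elements of $I$, we find a subset of density at least $(2n)^{-2n}$ which satisfies (iii). We call this step \emph{colouring}.

For $S \subseteq I$, we write $z_S$ for the restriction of $z$ to $S$, and we put
\[ G_S = \{ z_S \ | \ z \in G\} \quad \text{and} \quad W(S) = X^{|S|} p^{-|S \cap F|}. \]
The \emph{sum} of $u \in G_S$ is the vector $\sum_{i \in S} \eta_i \gamma(u_i)$, and $r_S(h)$ denotes the number of $u \in G_S$ with sum $h$. We say that $G$ has \emph{deficit at most $D$} if
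\[ |G|^2 \gtrsim W(I) p^{-D}. \]
This property is inherited by subsets of density $\gg 1$. The parameters $n$ and $D \geq 0$ will always be bounded in terms of $k$, so that
\begin{equation} \label{big}
|G| \geq X^n p^{-O(1)}.
\end{equation}
We call $G$ \emph{short} if $2n \leq \sigma$. Finally, a set $P \subseteq C$ is \emph{separated} if, for each $z \in G$, the entries $z_i$ with $i \in P$ are pairwise incongruent modulo $p$.

After colouring, Lemma \ref{prime} supplies two configurations with $n = s$ in which $C$ is separated. The first, $G_0$, has no fine indices and has deficit at most $0$. The second, $G_1$, has one fine index and satisfies $|G_1| \gtrsim X^s/p$, so that its deficit is at most $1$.

The last part of the next lemma is our analogue of \cite[Lemma 4.2]{Mu2020}.

\begin{lemma} \label{half}
Let $G$ be a configuration with $2n$ indices and deficit at most $D$, and let $S \subseteq I$.
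\begin{enumerate}
\item[(a)] We have $n \geq s$.
\item[(b)] If $|S| \leq \sigma$, then $\sum_h r_S(h)^2 \lesssim W(S)$.
\item[(c)] If $|I \setminus S| \leq \sigma$, then $\sum_h r_S(h)^2 \gtrsim W(S) p^{-D}$.
\item[(d)] If $|I \setminus S| \leq \sigma$ and $1 \leq |S| < s$, then $|G_S| \gtrsim W(S) p^{-D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each element of $G$ is a non-diagonal solution with $n$ variables on each side. Hence (a) follows from \eqref{minimal} and \eqref{big}.

For (b), let $f_i(\alpha)$ be the sum of $e(\alpha \cdot \gamma(x))$ over $x \in [X]$, restricted to $x \equiv \xi \pmod p$ when $i$ is fine. Then $\sum_h r_S(h)^2 \leq \int \prod_{i \in S} |f_i|^2$, and we apply H\"older's inequality and Theorem \ref{vmvt}.

For (c), put $T = I \setminus S$. We have $|G| \leq \sum_h r_S(h) r_T(-h)$. The Cauchy-Schwarz inequality and (b) now give $|G|^2 \lesssim W(T) \sum_h r_S(h)^2$, as required.

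For (d), two elements $u, u' \in G_S$ with the same sum form a solution of the Vinogradov system with $|S|$ variables on each side. One of $u_i$, $u_i'$ appears on each side for every $i \in S$. By (iii), this solution is diagonal only when $u = u'$. Therefore
\[ \sum_h r_S(h)^2 \leq |G_S| + O(X^{|S| - \delta_0}). \]
As $W(S)p^{-D} \geq X^{|S| - \delta_0/2}$, the conclusion follows from (c).
\end{proof}

\section{Proof of Theorem \ref{main}}

We first show that a configuration with few coarse indices has a large deficit.

\begin{lemma} \label{obstruct}
Let $G$ be a short configuration with deficit at most $D$ and with fewer than $s$ coarse indices. If $G$ has a separated set of size $l$, where $1 \leq l \leq k$, then $D \geq l(l+1)/2$.
\end{lemma}

\begin{proof}
Let $P$ be the separated set, and let $z \in G$. Since the signs add up to zero, the binomial theorem gives $\sum_{i \in I} \eta_i (z_i - \xi)^j = 0$ for $1 \leq j \leq k$. It follows from (ii) that
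\[ \sum_{i \in C} \eta_i (z_i - \xi)^j \equiv 0 \pmod{p^j} \quad (1 \leq j \leq l). \]
Fix the entries indexed by $C \setminus P$. Then $\sum_{i \in P} \eta_i (z_i - \xi)^j$ is determined modulo $p^j$ for each $j \leq l$, and so these $l$ quantities can be chosen modulo $p^l$ in at most $p^{l(l-1)/2}$ ways. By Lemma \ref{linnik}, each choice leaves at most $l!$ possibilities for $z_P$ modulo $p^l$. Hence
\[ |G_C| \ll X^{|C| - l} \, p^{l(l-1)/2} \, (X/p^l)^l = X^{|C|} p^{-l(l+1)/2}. \]
On the other hand, Lemma \ref{half}(d) gives $|G_C| \gtrsim X^{|C|} p^{-D}$. Since $p \geq X^{\tau}$, we must have $D \geq l(l+1)/2$.
\end{proof}

The following construction, which we carry out in \S4, is in conflict with Lemma \ref{obstruct}.

\begin{lemma} \label{build}
There is an absolute constant $c_0$ such that, if $s \geq c_0$ and $2s + c_0 s^{3/4} \leq \sigma$, then there exists a short configuration which has fewer than $s$ coarse indices, deficit at most $2s + c_0 s^{3/4}$, and a separated set of size at least $3 \sqrt{s}$.
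\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c$ be large in terms of $c_0$. If the theorem fails in degree $k$, then the least counterexample $s$ satisfies $k < s \leq k^2/4 - ck^{3/2}$. In particular $k > 16c^2$, so $s$ is large, and
\[ 2s + c_0 s^{3/4} < \min\{ \sigma, 9s/2 \}. \]
We apply Lemma \ref{obstruct} to the configuration from Lemma \ref{build}, with $l = \min\{k, \lceil 3\sqrt{s} \rceil\}$. This gives
\[ 2s + c_0 s^{3/4} \geq l(l+1)/2 \geq \min\{\sigma, 9s/2\}, \]
which is a contradiction.
\end{proof}

\section{Proof of Lemma \ref{build}}

Let $G$ be a configuration with $2n$ indices. For $T \subseteq I$, we define the \emph{closure} $\overline{T}$ to be the set of those $i \in I$ for which $z_i$ is a function of $z_T$ on $G$. Then $T \subseteq \overline{T}$, the set $\overline{T}$ is its own closure, and closures can only grow when we pass to a subset of $G$.

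We call $G$ \emph{stable} if, whenever $i \notin \overline{T}$, there is no subset of $G$ of density at least $1/(16n^2)$ on which $z_i$ is a function of $z_T$. If $G$ is not stable, then passing to such a subset increases the number of pairs $(T,i)$ with $i \in \overline{T}$. This can happen at most $2n \cdot 2^{2n}$ times. Hence every configuration contains a stable one of density $\gg 1$.

Our basic operation glues two copies of $G$ along a closed set of indices.

\begin{lemma} \label{double}
Let $G$ be a short, stable configuration with deficit at most $D$. Let $T \subseteq I$, and suppose that $S = I \setminus \overline{T}$ is non-empty. Then there is a configuration with index set $S \times \{1,2\}$, with fine indices $(F \cap S) \times \{1,2\}$, and with deficit at most $2D$. If $P$ is separated in $G$, then each of $(P \cap S) \times \{1\}$ and $(P \cap S) \times \{2\}$ is separated in the new configuration. In particular, $|S| \geq s$.
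\end{lemma}

\begin{proof}
Let $i \in S$. We call an element $u \in G_S$ with sum $h$ \emph{$i$-popular} if at least $r_S(h)/(4n)$ of the elements of $G_S$ with sum $h$ have $i$-th entry $u_i$. For each $h$, the $i$-th entries of such elements take at most $4n$ values. By (i), the sum of $z_S$ is a function of $z_T$. Hence the set of $z \in G$ for which $z_S$ is $i$-popular has a subset of density at least $1/(4n)$ on which $z_i$ is a function of $z_T$. By stability, there are at most $|G|/(4n)$ such $z$.

Let $G^*$ be the set of $z \in G$ for which $z_S$ is not $i$-popular for any $i \in S$. Then $|G^*| \geq |G|/2$. Write $r^*(h)$ for the number of elements of $G^*_S$ with sum $h$. If $u$ is one of these, then at most $r_S(h)/2$ elements $u' \in G_S$ with sum $h$ agree with $u$ in some coordinate. Thus the number of pairs $(u,u') \in G_S^2$ which have equal sums and differ in every coordinate is at least
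\[ \frac12 \sum_h r^*(h) r_S(h) \geq \frac12 \sum_h r^*(h)^2 \gtrsim W(S) p^{-D}, \]
where we have applied Lemma \ref{half}(c) to $G^*$.

We give the index $(i,1)$ the sign $\eta_i$, and $(i,2)$ the sign $-\eta_i$. The pairs just counted then satisfy (i) and (ii). By property (iii) of $G$, each of them has distinct entries. After colouring, we obtain a configuration whose size has square $\gtrsim W(S)^2 p^{-2D}$. The claim about separated sets is clear, and the last claim follows from Lemma \ref{half}(a).
\end{proof}

Once there are enough fine indices, we can iterate Lemma \ref{double} to remove coarse indices.

\begin{lemma} \label{iterate}
Let $G$ be a configuration with $a$ fine and $b$ coarse indices, where $a + b = 2n$. Suppose that $G$ has deficit at most $D$, and a separated set $P$ with $|P| < s/2$. Let $t \geq 1$ be an integer such that
\[ 2(n+t) \leq \sigma \quad \text{and} \quad 2^{t-1}(2s - b + a - 4) \geq s-1. \]
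Then there is a short configuration with fewer than $s$ coarse indices, deficit at most $2^t D$, and a separated set of size at least $|P| - (n-s) - t$.
\end{lemma}

\begin{proof}
We describe one step. Pass to a stable subset of $G$, and choose a set $S_0 \supseteq P$ of $n+1$ indices, of which exactly $\max\{|P|, n+1-a\}$ are coarse. Let $T = I \setminus S_0$. By \eqref{big}, we have $|G| > X^{n-1} = X^{|T|}$, and so $\overline{T} \neq I$. We apply Lemma \ref{double}, noting that $S \subseteq S_0$. Using primes for the parameters of the new configuration, and putting $P' = (P \cap S) \times \{1\}$, we have
\[ s \leq n' \leq n+1, \qquad |P| - (n+1-n') \leq |P'| \leq |P|, \]
and
\[ b' \leq \max\{ 2|P|, \ b - a + 2 \}. \]
If $b' \geq s$, then the maximum is attained by its second term. Since $a = 2n - b \geq 2s - b$, we then get
\begin{equation} \label{grow}
2s - b' - 2 \ \geq \ 2s - b + a - 4 \ \geq \ 2(2s - b - 2).
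\end{equation}

We repeat this step until there are fewer than $s$ coarse indices. During the first $t$ steps, all the configurations are short. Suppose that $t$ steps leave $b_t \geq s$ coarse indices. Using the first inequality in \eqref{grow} for the first step, and both inequalities for the later steps, we find that
\[ 2s - b_t - 2 \geq 2^{t-1}(2s - b + a - 4) \geq s - 1, \]
which is absurd. So the process stops after at most $t$ steps. Each step at most doubles our bound for the deficit and decreases $|P| - n$ by at most $1$. As the final configuration has at least $2s$ indices, the lemma follows.
\end{proof}

Lemma \ref{iterate} is of no use for $G_1$, which has $2s - b + a - 4 = -2$. The difficulty is that the closure $\overline{T}$ may swallow the few fine indices that are available. The next two lemmas deal with this. The first joins an arbitrary odd number of copies of a configuration in a chain.

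\begin{lemma} \label{chain}
Let $G$ be a short configuration with $2s$ indices, $a \geq 1$ of them fine, and with deficit at most $a$. Suppose that $C$ is partitioned into sets $L, M, R$ with $|L| = |R| = s-a$ and $|M| = a$, such that
\[ \overline{L \cup M} = \overline{R \cup M} = I. \]
Let $m \leq s$ be odd. Then there is a configuration with index set $L \cup R \cup ((M \cup F) \times [m])$, with fine indices $F \times [m]$, and with deficit at most $ma$. In this configuration, the closure of $L \cup (M \times [m])$ is the whole index set, and every separated subset of $R$ remains separated.
\end{lemma}

\begin{proof}
We have $|G| \gtrsim X^s p^{-a}$. Consider pairs $z, z' \in G$ which agree on $L \cup F$. Their restrictions to $R \cup M$ have the same sum, and these restrictions determine $z$ and $z'$. By Lemma \ref{half}(b), there are $\lesssim X^s$ such pairs. So only $o(|G|)$ elements of $G$ lie in fibres of $z \mapsto z_{L \cup F}$ of size greater than $p^{a+1}$. We delete these elements, and do the same for $z \mapsto z_{R \cup F}$.

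Next, put $\Delta = |G|/(8X^{s-a})$, so that $\Delta \gtrsim X^a p^{-a}$. We repeatedly delete any fibre of $z \mapsto z_L$ or of $z \mapsto z_R$ which has fewer than $\Delta$ remaining elements. This removes at most $|G|/4$ elements in total. We are left with a set $G'$ with $|G'| \geq |G|/2$, in which every non-empty fibre of either map has at least $\Delta$ elements. In such a fibre, the number of $z$ with a prescribed value of $z_i$ is at most $X^{a-1}$ when $i \in M$, and at most $X^{a-1} p^{a+1}$ when $i \in F$. Both of these bounds are $o(\Delta)$.

We now choose $z^{(1)}, \dots, z^{(m)} \in G'$ in turn. We require that $z^{(j+1)}$ agrees with $z^{(j)}$ on $R$ when $j$ is odd, and on $L$ when $j$ is even. We also require that $z_i^{(1)}, \dots, z_i^{(m)}$ are distinct for each $i \in M \cup F$. By the previous paragraph, the number of such chains is at least
\[ |G'| (\Delta/2)^{m-1} \gtrsim X^{s + (m-1)a} p^{-ma}. \]
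To each chain, we associate the tuple made up of $z^{(1)}_L$, $z^{(m)}_R$ and the $z^{(j)}_{M \cup F}$ for $1 \leq j \leq m$. Its $2(s + (m-1)a)$ entries are distinct. We keep the signs on $L \cup R$, and give $(i,j)$ the sign $(-1)^{j-1}\eta_i$. These signs add up to zero, and the alternating sum of the equations for $z^{(1)}, \dots, z^{(m)}$ shows that the tuple satisfies (i).

By our hypothesis on closures, $z^{(1)}_L$ and $z^{(1)}_M, \dots, z^{(m)}_M$ determine $z^{(1)}, \dots, z^{(m)}$ in succession. This proves the claim about the closure, and shows that different chains give different tuples. After colouring, we obtain a configuration with deficit at most $ma$, as required.
\end{proof}

The second lemma shows that, when half of the entries determine the rest, each of the other entries depends on nearly all of them.

\begin{lemma} \label{basis}
Let $G$ be a short configuration with $2n$ indices and deficit $O(1)$. Suppose that $B \subseteq I$ satisfies $|B| = n$ and $\overline{B} = I$, and let $i \notin B$. Then there are at most $n - s + 1$ indices $j \in B$ such that $i \in \overline{B \setminus \{j\}}$.
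\end{lemma}

\begin{proof}
Let $J$ be the set of these indices. We identify $G$ with the set $G_B \subseteq [X]^B$, and write $|G| = \theta X^n$, so that $p^{-O(1)} \leq \theta \leq 1$. We repeatedly delete the points on any line parallel to a coordinate axis which contains fewer than $\theta X/(2n)$ remaining points. There are $nX^{n-1}$ such lines in all, and so we are left with a set $G'$ with $|G'| \geq |G|/2$.

Moving within $G'$ along a line in a direction $j \in J$ does not change $z_i$. Starting from any point of $G'$ and moving once in each of these directions, we reach at least $(\theta X/(2n))^{|J|}$ distinct points. All of them have the same restriction to $S = (B \setminus J) \cup \{i\}$. Hence
\[ |G'_S| \leq X^n \big( \theta X/(2n) \big)^{-|J|} \leq X^{|S| - 1} p^{O(1)}. \]
If $|J| \geq n - s + 2$, then $|S| < s$, and this contradicts Lemma \ref{half}(d) for $G'$.
\end{proof}

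\begin{proof}[Proof of Lemma \ref{build}]
In this proof, implicit constants are absolute, and $s$ is large. Put $q = \lceil 5 \sqrt{s} \rceil$. We say that a configuration is \emph{of type $a$} if it has $2s$ indices, $a$ of them fine, deficit at most $a$, and two disjoint separated sets $P, P'$ of size $q$. Thus $G_1$ is of type $1$.

Suppose that $G$ is of type $a$ with $a < s^{1/4}$. We pass to a stable subset, and partition $C$ into sets $L \supseteq P'$, $M$ and $R \supseteq P$ with $|L| = |R| = s-a$ and $|M| = a$. If $\overline{L \cup M} \neq I$, then we apply Lemma \ref{double} with $T = L \cup M$. Here $S \subseteq R \cup F$ and $|S| \geq s = |R \cup F|$, so $S = R \cup F$. The new configuration is therefore of type $2a$, with separated sets $P \times \{1\}$ and $P \times \{2\}$. We argue in the same way if $\overline{R \cup M} \neq I$. Starting from $G_1$ and repeating this for as long as possible, we arrive at one of two cases.

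\emph{Case 1: there is a configuration of type $a$ with $s^{1/4} \leq a < 2s^{1/4}$.} It has $b = 2s - a$ coarse indices, so that $2s - b + a - 4 = 2(a-2)$. Let $t$ be the least integer with $2^t(a-2) \geq s-1$. Then $1 \leq t \ll \log s$, and Lemma \ref{iterate} applies. It gives a short configuration with fewer than $s$ coarse indices, with a separated set of size at least $q - t \geq 3\sqrt{s}$, and with deficit at most
\[ 2^t a \leq \frac{2sa}{a-2} = 2s + O(s^{3/4}). \]

\emph{Case 2: there is a configuration of type $a$, with $a < s^{1/4}$, which satisfies the hypotheses of Lemma \ref{chain} and has $P \subseteq R$.} Choose $t$ with $2\sqrt{s} < 2^t \leq 4 \sqrt{s}$, and let $m$ be the least odd natural number with $ma \geq 2^{-t}s + 2$. Then
\begin{equation} \label{sizem}
ma \leq 2^{-t}s + 2 + 2a < \sqrt{s}.
\end{equation}
We apply Lemma \ref{chain} and pass to a stable subset. This gives a short configuration with $2n_0$ indices, where $n_0 = s + (m-1)a$. It has $ma$ fine indices and deficit at most $ma$. The set $B = L \cup (M \times [m])$ consists of $n_0$ coarse indices, it is disjoint from $P$, and its closure is the whole index set.

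By Lemma \ref{basis}, each fine index lies in $\overline{B \setminus \{j\}}$ for at most $n_0 - s + 1 \leq ma$ values of $j \in B$. As $(ma)^2 < s \leq |B|$, we can choose $j \in B$ such that the closure of $T = B \setminus \{j\}$ contains no fine index. We apply Lemma \ref{double} with this set $T$. The resulting configuration has $2n_1$ indices for some $n_1 \leq n_0 + 1$, and deficit at most $2ma$. It has $a_1 = 2ma$ fine indices and
\[ b_1 \leq 2(n_0 + 1 - ma) = 2(s - a + 1) \leq 2s \]
coarse indices. Moreover, it has a separated set whose size lies between $q - (n_0 + 1 - n_1)$ and $q$. We note that
\[ 2^{t-1}(2s - b_1 + a_1 - 4) \geq 2^t (ma - 2) \geq s, \]
and that $2(n_1 + t) \leq 2s + O(\sqrt{s}) \leq \sigma$. Thus Lemma \ref{iterate} applies. It gives a short configuration with fewer than $s$ coarse indices, and with a separated set of size at least
\[ q - (n_0 + 1 - s) - t \geq 4\sqrt{s} - 1 - t \geq 3\sqrt{s}. \]
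By \eqref{sizem}, its deficit is at most
\[ 2^{t+1} ma \leq 2s + 2^{t+1}(2 + 2a) = 2s + O(s^{3/4}). \]
In both cases we have the required configuration, provided that $c_0$ is large enough.
\end{proof}

\section{Proof of Theorem \ref{small}}

Here a single gluing suffices. We look for two solutions which are congruent to each other in every coordinate, and we bound the number of such pairs by orthogonality. This is close in spirit to the use of nearby triples by Cushman, Demeter and Wu \cite{CDW2026} in their work on convex curves. Put $N = 4k$ and $Q = p^N$, and define
\[ g(\alpha) = \sum_{\substack{x, y \in [X], \ x \neq y \\ x \equiv y \ (\mathrm{mod} \ Q)}} e\big( \alpha \cdot (\gamma(x) - \gamma(y)) \big). \]
The proof of the following estimate is a $p$-adic form of the iteration of Pramanik and Seeger \cite{PS2007} for cones. It uses Newton's identities in place of decoupling, in the manner of \cite{GGPRY2021}.

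\begin{lemma} \label{cone}
If $k \geq 2$, then $\| g \|_{2k-2} \lesssim p X Q^{-1/2}$.
\end{lemma}

\begin{proof}
We split $g$ into $O(p/\tau)$ sums, according to the values of $v \geq N$ and $w \not\equiv 0 \pmod p$ for which $x - y \equiv w p^v \pmod{p^{v+1}}$. Fix one of these sums. For $0 \leq j \leq N$ and a residue class $\beta$ modulo $p^j$, let $g_{j,\beta}$ be the part of it in which $x \equiv \beta \pmod{p^j}$.

Let $j < N$. The integral of $|g_{j,\beta}|^{2k-2}$ counts solutions to
\[ \sum_{i=1}^{k-1} (x_i^m - y_i^m) = \sum_{i=k}^{2k-2} (x_i^m - y_i^m) \quad (1 \leq m \leq k) \]
in which each pair $(x_i,y_i)$ occurs in $g_{j,\beta}$. Write $x_i = \beta + p^j \tilde{x}_i$ and $y_i = \beta + p^j \tilde{y}_i$. The new variables satisfy the same system. Since $v > j$, we have
\[ p^{j-v} (\tilde{x}_i^m - \tilde{y}_i^m) \equiv m w \tilde{x}_i^{m-1} \pmod p. \]
Hence $(\tilde{x}_1, \dots, \tilde{x}_{k-1})$ and $(\tilde{x}_k, \dots, \tilde{x}_{2k-2})$ have the same first $k-1$ power sums modulo $p$. By Newton's identities, these tuples are rearrangements of each other modulo $p$. It follows that
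\[ \int |g_{j,\beta}|^{2k-2} \leq (k-1)! \int \Big( \sum_{\beta'} |g_{j+1,\beta'}|^2 \Big)^{k-1}, \]
where $\beta'$ runs over the classes modulo $p^{j+1}$ contained in $\beta$. By Minkowski's inequality,
\[ \| g_{j,\beta} \|_{2k-2}^2 \ll \sum_{\beta'} \| g_{j+1,\beta'} \|_{2k-2}^2 . \]
In each sum $g_{N,\beta}$, both variables lie in a single progression with at most $X/Q + 1$ terms. As $2k - 2 \leq \sigma$, Theorem \ref{vmvt} gives $\| g_{N,\beta} \|_{2k-2} \lesssim X/Q$. Applying the last display for $j = 0, \dots, N-1$, we obtain $\| g_{0,0} \|_{2k-2}^2 \lesssim Q (X/Q)^2$. We finish by summing over $v$ and $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Suppose that the least counterexample satisfies $k+1 \leq s \leq 2k-3$. Let $G = G_0$, and let $S$ be a set of $s+1$ indices. By Lemma \ref{half}(c), we have $\sum_h r_S(h)^2 \gtrsim X^{s+1}$. For each $h$, the elements of $G_S$ with sum $h$ lie in $O(Q^{s+1-k})$ classes modulo $Q$. To see this, fix $s+1-k$ of the entries modulo $Q$, and apply Lemma \ref{linnik} to the others. By the Cauchy-Schwarz inequality, the number of pairs $u, u' \in G_S$ with equal sums and with $u \equiv u' \pmod Q$ is
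\begin{equation} \label{close}
\gtrsim X^{s+1} Q^{k-s-1}.
\end{equation}

We classify these pairs by the number $r$ of coordinates in which they differ. There are at most $|G| \lesssim X^s$ pairs with $r = 0$. If $1 \leq r < s$, then by (iii), the differing coordinates form a non-diagonal solution with $r$ variables on each side. Thus \eqref{minimal} shows that there are $O(X^{s+1-\delta_0})$ such pairs. Both bounds are negligible in comparison with \eqref{close}.

In the remaining cases we have $s \leq r \leq s+1 \leq 2k-2$. By Lemma \ref{cone}, the number of such pairs is
\[ \ll \sum_{r \in \{s, s+1\}} X^{s+1-r} \int |g|^r \lesssim X^{s+1} p^{s+1} Q^{-s/2}. \]
Comparing this with \eqref{close}, we get $Q^{k-1-s/2} \lesssim p^{s+1}$. But the left hand side is at least $Q^{1/2} = p^{2k}$, while the right hand side is at most $p^{2k-2}$. This contradiction proves the theorem.
\end{proof}

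\section{Variants and Further Applications}

Since our theorems save a power of $X$, they extend at once to bounded weights and to moderately sparse sets. For $A \subseteq [X]$, let $J_{s,k}(A)$ count the solutions to \eqref{vin} with variables in $A$. As in \cite{Mu2020}, we put $\mathscr{A} = \{ \gamma(a) \ | \ a \in A\}$, and we write $s\mathscr{A}$ for the $s$-fold sumset of $\mathscr{A}$.

\begin{theorem} \label{weights}
Let $s$ and $k$ satisfy the hypothesis of Theorem \ref{main} or of Theorem \ref{small}. Then there exists $\delta = \delta(k) > 0$ such that, for all complex numbers $\mathfrak{a}_x$ with $|\mathfrak{a}_x| \leq 1$, we have
\[ \int \Big| \sum_{x \leq X} \mathfrak{a}_x e(\alpha \cdot \gamma(x)) \Big|^{2s} d\alpha = s! \Big( \sum_{x \leq X} |\mathfrak{a}_x|^2 \Big)^s + O(X^{s-\delta}). \]
Moreover, if $A \subseteq [X]$ and $|A| \geq X^{1 - \delta/(2s)}$, then as $X \to \infty$,
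\[ J_{s,k}(A) \sim s! |A|^s \quad \text{and} \quad |s\mathscr{A}| \sim |A|^s/s!. \]
\end{theorem}

\begin{proof}
We may assume that $\delta \leq 1$. On expanding the integral, the diagonal solutions contribute the main term up to an error $O(X^{s-1})$, and the others contribute at most $N_{s,k}(X)$ in absolute value. Taking $\mathfrak{a}$ to be the indicator function of $A$ gives the formula for $J_{s,k}(A)$. For the last claim, we note that
\[ \frac{|A|^{2s}}{J_{s,k}(A)} \leq |s\mathscr{A}| \leq \binom{|A| + s - 1}{s}, \]
where the first inequality is the Cauchy-Schwarz inequality.
\end{proof}

In the same range, Theorem \ref{vmvt} alone gives only $|s\mathscr{A}| \gg X^{-\epsilon} |A|^s$, which is the estimate used in \cite{Mu2020}.

We end by locating the factor of two that separates Theorem \ref{main} from Conjecture \ref{conj}. Lemma \ref{obstruct} excludes every deficit below $k(k+1)/2$, while Lemma \ref{build} produces a deficit of about $2s$ rather than $s$. In Case 1 of its proof, the loss occurs because the number of fine indices essentially doubles at each step, and so may overshoot $s$. In Case 2, it occurs because up to half of the fine indices may fall into the closure $\overline{T}$ in Lemma \ref{iterate}. We do not know how to avoid these losses, and Conjecture \ref{conj} remains open for the values of $s \geq k+2$ not covered by Theorems \ref{main} and \ref{small}.

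\end{document}
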